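\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\vt}{\vartheta}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Complex multiplication for cyclic covers]{Complex multiplication for cyclic covers of the projective line}
\author{Claude}
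\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a cyclic cover of $\PP^1_\C$ of degree $N$, branched at $n\geqslant 4$ points. Assume that its local exponents satisfy no linear relation with coefficients bounded by a certain power of $\log N$, apart from the vanishing of their sum. We prove that the primitive part of the Jacobian of $X$ does not have complex multiplication, wherever the branch points lie. There is no restriction on $n$ or on the factorization of $N$, so this determines all the CM points of almost all the Deligne--Mostow families, in every dimension. The proof takes place at one small prime $\ell\nmid N$ and covers both good and bad reduction.
\end{abstract}

\maketitle

\noindent{\bf MSC (2020):} 11G15 (primary), 14H40, 14F30, 14G35 (secondary).

\noindent{\bf Keywords:} complex multiplication, cyclic covers, Andr\'e--Oort problem, crystalline periods.

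\section{Introduction}
Abelian varieties with complex multiplication (CM) are dense in moduli, but few of them are expected to be Jacobians: Coleman's conjecture \cite{Co} allows only finitely many in each large genus. Cyclic covers of the line are the classical test case. They gave the counterexamples of de Jong and Noot in low genus \cite{dJN}, and Moonen \cite{Mo} showed that exactly twenty of their positive-dimensional families are special subvarieties. In any other family the CM fibres are not Zariski dense, by the Andr\'e--Oort conjecture, proved for Siegel varieties by Tsimerman \cite{Ts}. This leaves the problem of finding them, or even of deciding whether there are any.\\

\noindent We solve this problem for almost all families. Let $n\geqslant 4$ and let $\mu=(\mu_1,\dots,\mu_n)\in(\Q/\Z)^n$ be an element of order $N\geqslant 3$, with nonzero entries adding up to $0$. For a configuration $e=(e_1,\dots,e_n)$ of distinct points of $\PP^1(\C)$, with $e_n=\infty$, let $X_e$ be the smooth projective curve
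\[ y^N=\prod_{i<n}(x-e_i)^{N\mu_i}\ . \]
Let $A_e$ be the primitive part of its Jacobian, on which the covering group acts through $\Z[\zeta_N]$. We call $\mu$ {\em $H$-generic} if the relations $\sum m_i\mu_i=0$ with integers $|m_i|\leqslant H$ all have $m_1=\dots=m_n$.

\begin{thm}\label{Main}
For every $n\geqslant 4$ there is an effective constant $C=C(n)$ such that, if $\mu$ is $(\log N)^C$-generic, then $A_e$ does not have CM for any configuration $e$. In particular no curve dominating an $X_e$ has a CM Jacobian.
\end{thm}

\noindent For generic $\mu$ the varieties $A_e$ have abelian limits along the whole boundary of the space $\ov{M}_{0,n}$ of stable configurations, and we obtain the complete list of CM points.

\begin{cor}\label{CorMain}
Fix $n\geqslant 4$. For all $\mu$ of order $N$, apart from a proportion $O((\log N)^{C'}/N)$ with $C'=C'(n)$, the CM points of $\ov{M}_{0,n}$ are exactly its zero-dimensional boundary strata.
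\end{cor}

\noindent These are the families of Deligne and Mostow \cite{DM}, whose maps to Shimura varieties were studied by Cohen and Wolfart \cite{CW}. For $n=4$ their CM points govern the algebraic values of the Gauss hypergeometric function (Wolfart \cite{Wo}), and the finiteness statement needed there is due to Edixhoven and Yafaev \cite{EY}. Explicit descriptions are available for arithmetic monodromy groups (see \cite{Ar} and \cite{Bh}). Binyamini and Masser \cite{BM} have an effective Andr\'e--Oort theorem for non-compact curves in Hilbert modular varieties. The families in Theorem \ref{Main} have no cusps and have arbitrary dimension, and we do not use the Andr\'e--Oort conjecture.\\

\noindent Our proof is local at a prime $\ell=O(\log N)$ not dividing $N$. The multiples of $\mu$ contain every short string of $\ell$-adic digits, so we can choose eigenspaces of the cohomology on which the periods are easy to compute. Equidistribution of digits is used in a similar spirit by Ferrero and Washington \cite{FW}. We also use the obstruction of Dwork and Ogus \cite{DO} to canonical liftings of Jacobians, which was applied to cyclic covers in \cite{dJN} and \cite{Mo}, and Boxall's device \cite{Bo} of passing to the last $\ell$-power of a Galois element which still acts nontrivially. Since $\ell$ is chosen before $e$, most of the work concerns configurations which are highly ramified at $\ell$ or have bad reduction there.\\

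\noindent The paper is organized as follows. Section \ref{SecNot} fixes the notation. Section \ref{SecTr} estimates parallel transport when the exponents are $\ell$-adically small. In Section \ref{SecGal} we compare a CM point with its Galois conjugates and show that it lies near the centre of its residue polydisc. Sections \ref{SecBad} and \ref{SecGood} then exclude bad and good reduction respectively.

\section{Setting and notations}\label{SecNot}
We put $r=n-2$. All implied constants depend only on $n$. Since $N\mu_1=0$, enlarging $C$ makes Theorem \ref{Main} empty for small $N$, so we take $N$ large. By genericity $\sum_{i\in I}\mu_i\neq 0$ for every proper nonempty set $I$ of indices.

\subsection{Eigenspaces}\label{SubEig}
One has $H^1_{dR}(A_e)=\bigoplus H_j$, where $j$ runs over $(\Z/N)^\times$ and $H_j$ is the $r$-dimensional eigenspace of $H^1_{dR}(X_e)$ for the character of $y^{-j}$. If $\theta\in(0,1)^n$ is the vector of fractional parts of $j\mu$, then $F^1H_j$ has the basis
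\[ x^m\prod_{i<n}(x-e_i)^{-\theta_i}\,dx\ ,\qquad 0\leqslant m\leqslant \theta_1+\dots+\theta_n-2\ . \]
In particular it is a line when $\sum\theta_i=2$.

A {\em lift} of $j\mu$ is a vector $\vt\in\Q^n$ with $\vt\equiv j\mu \pmod{\Z^n}$ and $\sum\vt_i=0$. We write $\vt_I=\sum_{i\in I}\vt_i$ and
\[ U=\prod_{i<n}(x-e_i)^{-\vt_i}\ ,\qquad \omega_i=\frac{U\,dx}{x-e_i}\quad (i<n)\ ,\qquad \omega_n=0\ . \]
A star denotes the same objects for $-\vt$. The $\omega_i$ span $H_j$, with the single relation $\sum\vt_i\omega_i=0$ (see \cite[\S 2]{DM}). Differentiating, one finds the Gauss--Manin connection
\begin{equation}\label{GM}
\nabla\omega_i=-\sum_{m\neq i,n}\vt_m(\omega_i-\omega_m)\dlog(e_i-e_m)\qquad(i<n)\ .
\end{equation}
We divide the cup product $H_j\times H_{-j}\to\C$ by $\pm N$. The residue formula then gives
\begin{equation}\label{Cup}
\langle\omega_i,\omega_m^*\rangle=\delta_{im}/\vt_i+1/\vt_n\qquad (i,m<n)\ .
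\end{equation}
Hence, for distinct indices $a,b,c,d$, the forms $\xi=\omega_a-\omega_b$ and $\xi^*=\omega^*_c-\omega^*_d$ satisfy
\begin{equation}\label{KS}
\langle\xi,\xi^*\rangle=0\ ,\qquad
\langle\nabla\xi,\xi^*\rangle=\dlog\frac{(e_a-e_c)(e_b-e_d)}{(e_b-e_c)(e_a-e_d)}\ ,
\end{equation}
where factors involving $e_n$ are omitted. Finally, the exactness of $d(xU)$ gives
\begin{equation}\label{Eta}
(1+\vt_n)\,U\,dx=\sum_{i<n}\vt_ie_i\omega_i\qquad\text{in } H_j\ .
\end{equation}

\subsection{The prime $\ell$}
Let $\ell$ be the least prime which does not divide $N$ and exceeds a large constant $\ell_0(n)$. Let $k$ be the least integer with $k\geqslant 8(2r+3)$ and $\ell^k\geqslant(\log N)^8$. Then $\ell^k\leqslant(\log N)^{O(1)}$. We put
\[ \rho=\ell^{-2r-3}\geqslant \ell^{-k/8}\ . \]
Let $\F=\ov{\F}_\ell$, $W=W(\F)$, $K_0=W[1/\ell]$ and $K_1=K_0(\ell^{1/r!})$. As $\ell>r$, the field $K_1$ contains every extension of $K_0$ of degree at most $r$. The valuation is normalized by $v(\ell)=1$.

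\begin{lem}\label{Digits}
Assume $C$ is large enough. Given $x_0,\dots,x_r\in\R^{n-1}$ and $y_0,\dots,y_r\in\Z_\ell^{n-1}$, there is $j\in(\Z/N)^\times$ such that, for each $i$, the element $\ell^{4ki}j\mu$ has a lift whose first $n-1$ coordinates are within $\ell^{-k}$ of $x_i$ and congruent to $y_i$ modulo $\ell^{2k}$.
\end{lem}

\begin{proof}
We drop the last coordinate. Choose $a_i\in\Z^{n-1}$ with $a_i\equiv-y_i \pmod{\ell^{2k}}$. If $\ell^{4ki-2k}j\mu$ has a representative $x$ within $\ell^{-3k}$ of $\ell^{-2k}(a_i+x_i)$, then $\ell^{2k}x-a_i$ is a suitable lift. Multiplication by $\ell^{4k}$ maps any cube of radius $\ell^{-3k}/2$ onto $(\R/\Z)^{n-1}$. So all $r+1$ conditions hold when $\ell^{-2k}j\mu$ lies in a certain cube of radius $\ell^{-4kn}$.

Put $Y=\ell^{5kn^2}$. For large $C$ the element $\mu$ is $Y^{2n+2}$-generic. If $m\in\Z^{n-1}$ and $0<\max|m_i|\leqslant Y$, then $m\cdot\mu$ has order $q>Y^{2n+1}$. The mean of $\exp(2\pi\sqrt{-1}\,j\,m\cdot\mu)$ over $j$ is a normalized Ramanujan sum, of absolute value at most $1/\phi(q)=O(Y^{-n})$. By the Erd\H{o}s--Tur\'an--Koksma inequality the points $j\mu$ have discrepancy $O(1/Y)$, which is smaller than the volume of our cube.
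\end{proof}

\noindent We call a lift {\em small} if $|\vt_i|\leqslant 2$ for all $i$ and $\vt_i\equiv\ell^k\pmod{\ell^{k+1}}$ for $i<n$. Then $v(\vt_I)=k$ for all nonempty $I\subseteq I_0:=\{1,\dots,n-1\}$. For a small lift, let $M$ be the free $W$-module of rank $r$ spanned by the $\omega_i$. By \eqref{Cup}, the pairing $\ell^k\langle\ ,\ \rangle$ on $M\times M^*$ is perfect. We identify $M$ with $W^{n-1}/W(1,\dots,1)$ by
\begin{equation}\label{Ident} (w_i)\longmapsto \ell^{-k}\sum_{i<n}\vt_iw_i\omega_i\ . \end{equation}
Define a projector $P_I$ of $M$ by
\[ P_I\omega_i=\omega_i-\vt_I^{-1}\sum_{m\in I}\vt_m\omega_m\quad(i\in I)\ ,\qquad P_I\omega_i=0\quad(i\notin I)\ . \]
In the coordinates \eqref{Ident}, it subtracts from the $w_i$ with $i\in I$ their $\vt$-weighted mean, and replaces the other $w_i$ by $0$. Its adjoint is $P_I^*$.

A small lift is {\em affine} if $(\vt_1,\dots,\vt_{n-1},\vt_n+2)\in(0,1)^n$. In this case $U\,dx$ spans $F^1H_j$, so by \eqref{Eta}
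\begin{equation}\label{Affine}
F^1H_j\ \text{is spanned by the vector}\ e=(e_1,\dots,e_{n-1})\ .
\end{equation}

\subsection{The residue polydisc}\label{SubDisc}
If some $A_e$ has CM then, by specialization, so does one with $e$ algebraic. We argue by contradiction, and fix such a configuration and an embedding $\ov{\Q}\subset\ov{K}_0$.

A {\em cluster} is a set $I\subsetneq I_0$ with $|I|\geqslant 2$ which consists of the indices of the $e_i$ lying in some disc. The set $\cN$ of clusters corresponds to the nodes of the stable reduction of $e$, and $\cN\cup\{I_0\}$ corresponds to its components. The {\em children} of $V\in\cN\cup\{I_0\}$ are the maximal clusters or singletons strictly contained in $V$.

Near the reduction of $e$, the scheme $\ov{M}_{0,n}$ has $n-3$ standard coordinates of the form
\begin{equation}\label{Coord} z_\alpha=(e_a-e_c)/(e_b-e_c)\ . \end{equation}
There is one for each cluster $I$, written $z_I=q_I$. For it, $a$ and $c$ lie in different children of $I$, and $b$ lies in the parent of $I$ but not in $I$. For the remaining coordinates $a,b,c$ lie in three different children of one $V$, and $z_\alpha$ is a Teichm\"uller unit plus a local parameter $t_\alpha$. We put $q_I=t_I^N$ and let $\cO=W[[t]]$ be the ring of power series in all the $t_I$ and $t_\alpha$. After an affine change of $x$, the universal configuration has $e_i\in W[[q_I,t_\alpha]]$ and
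\begin{equation}\label{Diff} e_i-e_m=(\text{unit})\cdot\prod_{I\in\cN,\ I\ni i,m}q_I\ . \end{equation}

Normalizing the universal stable curve in the cover gives a semistable curve over $\cO$. The primitive part $\mathcal A$ of its $\mathrm{Pic}^0$ is a direct factor up to an isogeny prime to $\ell$. Every node has a nontrivial stabilizer, because $\sum_I\mu_i\neq0$. So no faithful character occurs in the homology of the dual graph, and $\mathcal A$ is an abelian scheme. From now on $H_j$ denotes the eigenspace of $H^1_{dR}(\mathcal A/\cO)$, and $D_j$ its fibre at $t=0$. The crystalline Frobenius $\varphi:D_j\to D_{\ell j}$ satisfies $\ell D_{\ell j}\subseteq\varphi D_j$. We extend it to $D_j\otimes K_1$ by letting it fix $\ell^{1/r!}$.

The horizontal sections of $H_j$ converge on the open unit polydisc and identify the fibre at any point $t$ with $D_j\otimes\ov{K}_0$. Let $F_j(t)\subseteq D_j\otimes\ov{K}_0$ be the image of the Hodge filtration, and let $\cT$ denote the resulting parallel transport from a point $t'$ to $t$. We use the following case of \cite[Theorem 3.15]{BO}: {\em if $F_j(t)=F_j(t')$ for all $j$, then the identity of the special fibre lifts to a quasi-isogeny $\mathcal A_t\to\mathcal A_{t'}$.}

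Two points $t,t'$ with nonzero coordinates $t_I,t'_I$ are {\em neighbours} if all the $t_I'/t_I$ are principal units. In that case we put $h_\alpha=z_\alpha(t')/z_\alpha(t)-1$ for all $\alpha$, clusters included.

\subsection{Eigenlines}\label{SubLines}
Let $t$ be a point above our CM configuration. The Mumford--Tate group of $A_e$ is a torus commuting with $\zeta_N$. So $\End(A_e)\otimes\Q$ contains an \'etale $\Q(\zeta_N)$-algebra $L$ of degree $r$, over which $H_1(A_e,\Q)$ is free of rank one. Thus $L$ has exactly $r$ eigenlines in each $D_j\otimes\ov{K}_0$. They are defined over $K_1$, and $\varphi$ carries those of $D_j$ to those of $D_{\ell j}$. Each $F_j(t)$ is a sum of eigenlines, and is therefore defined over $K_1$.

\section{Parallel transport for small exponents}\label{SecTr}
This section does not use complex multiplication. Fix a small lift $\vt$, a subset $\Lambda\subseteq\cN$, and a base point $t^0$ with values in $B$, where $B$ is $W[[u]]$ or the ring of integers of a finite extension of $K_0$. For $\alpha\notin\Lambda$ write $z_\alpha=z_\alpha(t^0)(1+h_\alpha)$, and take as variables
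\[ \mathbf x=\big((q_I)_{I\in\Lambda},(h_\alpha)_{\alpha\notin\Lambda}\big)\ . \]
By \eqref{GM} and \eqref{Diff}, in the frame $M$ one has
\[ \nabla=d-\sum_{I\in\Lambda}\vt_IP_I\frac{dq_I}{q_I}-\Gamma\ , \]
where $\Gamma$ is a regular $1$-form with coefficients in $\ell^k\End(M)\otimes B[[\mathbf x]]$. The projectors $P_I$, for $I\in\cN$, commute with each other.

\begin{lem}\label{Gauge}
There is a series $G=1+\sum_{m\geqslant1}G_m$, with $G_m\in\End(M)\otimes B[1/\ell][\mathbf x]$ homogeneous of degree $m$, such that
\[ \Pi=\prod_{I\in\Lambda}t_I^{-N\vt_IP_I}\cdot G \]
satisfies $d\circ\Pi=\Pi\circ\nabla$. Moreover:
\begin{itemize}
\item[{\bf 1.}] $G$ commutes with $P_I$ modulo $q_I$, for every $I\in\Lambda$;
\item[{\bf 2.}] $v(G_m)\geqslant k-\log_\ell m$ for $1\leqslant m<\ell^k$;
\item[{\bf 3.}] $v(G_m)+\rho\max(m-n,0)\geqslant 2$ for all $m\geqslant 1$.
\end{itemize}
\end{lem}

\begin{proof}
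Put $R=\sum_\Lambda\vt_IP_I$, and let $\Gamma_i$ be the part of degree $i$ of the contraction of $\Gamma$ with the Euler vector field. Along this field the equation for $G$ is
\begin{equation}\label{Rec} (m-\mathrm{ad}\,R)\,G_m=-\sum_{i=1}^mG_{m-i}\Gamma_i\ ,\qquad G_0=1\ . \end{equation}
The operator $\mathrm{ad}\,R$ is diagonalizable over $W$. It has at most $n^2$ eigenvalues $\lambda$, which lie in $N^{-1}\Z\cap\ell^k\Z_\ell$ and have real absolute value at most $4n^2$. None of them is a nonzero integer. So \eqref{Rec} has a unique solution, and by flatness this solves the whole system. Taking the residue along $q_I=0$ gives {\bf 1}.

For $m<\ell^k$ we have $v(m-\lambda)=v(m)$, and {\bf 2} follows by induction. This proves {\bf 3} for $m<\ell^{k/2}$. In general $v(m-\lambda)\leqslant\log_\ell(N(m+4n^2))$. Counting the $m'\leqslant m$ in each class modulo $\ell^i$, for $i>k$, we get
\[ v(G_m)\geqslant-\sum_\lambda\sum_{m'\leqslant m}\max(v(m'-\lambda)-k,0)\geqslant-n^2\big(m\ell^{-k}+\log_\ell(N(m+4n^2))\big)\ . \]
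If $m\geqslant\ell^{k/2}$, then $m\rho\geqslant m\ell^{-k/8}\geqslant m^{3/4}$ and $\log N\leqslant m^{1/4}$. Since $\ell\geqslant\ell_0(n)$, this gives {\bf 3}.
\end{proof}

\noindent The $P_I$ with $I\in\Lambda$ split $M$ into blocks $M_V$, for $V\in\Lambda\cup\{I_0\}$. On $M_V$ the projector $P_I$ is $1$ if $I\supseteq V$ and $0$ otherwise. Let $Q_V$ be the product of the $q_I$ with $I\in\Lambda$ and $I\supseteq V$. Let $Q_{V'V}$ be the product of the $q_I$ with $I\in\Lambda$ containing exactly one of $V$ and $V'$. Then $Q_{V'}$ divides $Q_{V'V}Q_V$. By part {\bf 1}, the entry $M_V\to M_{V'}$ of $G-1$ is divisible by $Q_{V'V}$, a monomial of degree at most $n-3$. By part {\bf 3}, $G$ converges where all the variables have valuation at least $\rho$, and there
\begin{equation}\label{Block} v\big((G-1)_{V'V}\big)\geqslant 2+v(Q_{V'V})\ . \end{equation}

Two horizontal trivializations differ by a constant. So, for the base point $t$ and a neighbour $t'$, with variables $\mathbf x$ and $\mathbf x'$ in this domain,
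\begin{equation}\label{Transport}
\cT=G(\mathbf x)^{-1}\,Z\,G(\mathbf x')\ ,\qquad Z=\prod_{I\in\Lambda}\Big(1+\big((1+h_I)^{-\vt_I}-1\big)P_I\Big)\ .
\end{equation}
For points with coordinates in $uW[[u]]$ the same formula holds over $K_0[[u]]$.

\begin{prop}\label{Inj}
Let $t,t'$ be neighbours with values in $\ov{K}_0$. Assume that $v(q_I)\geqslant\rho$ for $I\in\Lambda$, that $v(h_\alpha)\geqslant\rho$ for $\alpha\notin\Lambda$, and that $\sum_{I\notin\Lambda}v(q_I)\leqslant 1$. If $F_j(t)=F_j(t')$ for all $j$, then $t=t'$.
\end{prop}

\begin{proof}
Suppose that $\delta=\max_\alpha|h_\alpha|$, taken over all coordinates, is nonzero. Choose an affine lift by Lemma \ref{Digits}. Let $e,e'$ be the two configurations, and give $M\otimes\ov{K}_0$ the norm
\[ \|w\|=\max_{i\neq m}\frac{|w_i-w_m|}{|e_i-e_m|}\ . \]
Then $\|e'\|=1$ and $\|P_I\|\leqslant1$ for all clusters $I$. Since $\ell$ divides $\vt_I$, we have $\|Z-1\|<\delta$.

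Write $|w|$ for the norm defined by the lattice $M$. For $w\in M_V\otimes\ov{K}_0$, formula \eqref{Diff} and the bound on $\sum_{I\notin\Lambda}v(q_I)$ give
\[ |\ell Q_V|\,\|w\|\leqslant|w|\leqslant|Q_V|\,\|w\|\ . \]
Hence \eqref{Block} implies $\|G(\mathbf x)-1\|\leqslant|\ell|$. In passing from $\mathbf x$ to $\mathbf x'$, a monomial in the $q_I$ alone changes by at most $\delta$ times its absolute value. Any other monomial vanishes at $\mathbf x$ and has a factor $h_\alpha$. Setting this factor aside and using part {\bf 3} of Lemma \ref{Gauge} again, we get $\|G(\mathbf x')-G(\mathbf x)\|\leqslant|\ell|\delta$. Therefore $\|\cT-1\|<\delta$.

By \eqref{Affine} the vector $e$ is proportional to $\cT e'$, and $\|\cT e'-e'\|<\delta$. So every ratio \eqref{Coord} has $|h_\alpha|<\delta$, a contradiction. Thus all the $h_\alpha$ vanish, and for neighbours this means $t=t'$.
\end{proof}

\noindent The next result supplies the hypothesis on the $h_\alpha$. Here $\ord$ is the order in $u$.

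\begin{prop}\label{Close}
Let $t,t'$ be neighbours with coordinates in $u\F[[u]]$. Assume that multiplication by $\ell^{2r}$ on the special fibre lifts to a homomorphism $\mathcal A_t\to\mathcal A_{t'}$ over $\F[u]/(u^s)$, and that $\ord q_I\geqslant s$ for $I\in\Lambda$. If $h_\alpha$ has the least order among the coordinates $\alpha\notin\Lambda$, then
\[ \ord z_\alpha(t)+\ell^{2r+1}\ord h_\alpha\geqslant s\ . \]
\end{prop}

\begin{proof}
We may assume $h_\alpha\neq0$. Lift $t$ and all the $h_\beta$ to $W[[u]]$ without changing their orders; this also lifts $t'$. Evaluate the Dieudonn\'e crystals on the divided power thickening $W[u]/(u^s)$ of $\F[u]/(u^s)$. The homomorphism gives a horizontal map equal to $\ell^{2r}$ at $u=0$. Hence $\ell^{2r}\cT$ preserves the lattices $H_j$ modulo $u^s$.

Write $z_\alpha$ as in \eqref{Coord} and put $S=\{a,b,c,n\}$. By Lemma \ref{Digits} there is a small lift $\vt$ such that the vector $\theta$, obtained by adding $1$ to $\vt_a$ and $\vt_b$, has entries close to $1/(4n)$ outside $S$ and nearly equal entries on $S$. The forms $\xi=\omega_a-\omega_b$ and $\xi^*=\omega_c^*$ are holomorphic. Up to factors independent of $x$, they have the shape $\prod(x-e_i)^{-\beta_i}dx$, with $\beta=\theta$ and $\beta=\mathbf 1_S-\theta$ respectively.

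We first make them integral over $\cO$. Along $t_I=0$ the line breaks into two sides. The $q_I$-order of such a form on one side exceeds its order on the other by $1-\sum\beta_i$, the sum being over the marked points on the first side. If $I\neq\alpha$, one side contains at least three points of $S$. Both forms have their smaller order on that side. There the two orders add up to $0$, because
\[ \xi\xi^*=\dlog\frac{x-e_a}{x-e_b}\cdot\dlog(x-e_c)\ . \]
If $I=\alpha$, the orders add up to $0$ on both sides, and they vary by less than $1$ between the sides. So $\xi$ and $\xi^*$ become sections of $H_j$ and $H_{-j}$ after multiplication by two Laurent monomials in the $t_I$ whose product divides $z_\alpha$. As the $t'_I/t_I$ are units,
\begin{equation}\label{Integral} \ell^{2r}z_\alpha(t)\,\langle\cT\xi,\xi^*\rangle\in W[[u]]+u^sK_0[[u]]\ . \end{equation}

We now compute this pairing. Modulo $u^s$ we can set $q_I=0$ for $I\in\Lambda$ in \eqref{Transport}. Then $\cT=Z\,G(0,h)$, and the two factors commute. Each $I\in\Lambda$ contains either all of $a,b,c$ or at most one of them. So $P_I\xi=\xi$, or $P_I\xi=0$, or $P_I^*\xi^*=0$, and $Z$ only multiplies the pairing by a unit of $W[[u]]$.

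By \eqref{KS}, the terms $-\Gamma_m/m$ in \eqref{Rec} contribute $\log(1+h_\alpha)$ to $\langle G(0,h)\xi,\xi^*\rangle$. By \eqref{Cup} and part {\bf 2} of Lemma \ref{Gauge}, the other terms of degree $m\leqslant\ell^{2r+1}$ have valuation at least $k-2\log_\ell m\geqslant0$. Therefore the first coefficient of $\langle G(0,h)\xi,\xi^*\rangle\in K_0[[u]]$ with valuation below $-2r$ occurs in order exactly $\ell^{2r+1}\ord h_\alpha$. Comparison with \eqref{Integral} proves the claim.
\end{proof}

\section{Galois conjugates of a CM point}\label{SecGal}
We return to the point $t$ of Section \ref{SubLines}. Let $\mathcal G=\Gal(\ov{K}_0/K_1)$ and let $\mathcal P$ be its wild inertia subgroup. Choose a finite Galois extension $K/K_1$ over which $t$ and the action of $L$ are defined.

\begin{lem}\label{Dich}
One of the following holds.
\begin{itemize}
\item[{\bf 1.}] There is $\sigma\in\mathcal P$ with $\sigma t\neq t$, such that multiplication by $\ell^{2r}$ on the special fibre lifts to a homomorphism $\mathcal A_t\to\mathcal A_{\sigma t}$.
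\item[{\bf 2.}] There are an abelian scheme $\mathcal B$ over $\cO_{K_1}$ and isogenies $\mathcal A_t\to\mathcal B\to\mathcal A_t$ over $\cO_K$ with composite $\ell^{2r}$.
\end{itemize}
\end{lem}

\begin{proof}
For $\sigma\in\mathcal G$ we have $F_j(\sigma t)=\sigma F_j(t)=F_j(t)$. So the identity lifts to a unique quasi-isogeny $f_\sigma:\mathcal A_t\to\mathcal A_{\sigma t}$. Let $T$ be the $\ell$-adic Tate module of $\mathcal A_t$. By uniqueness, $\Psi(\sigma)=f_\sigma^{-1}\circ\sigma$ is a representation of $\mathcal G$ on $T\otimes\Q$, which extends the natural one of $\Gal(\ov{K}_0/K)$ and commutes with $L$. The module $T\otimes\ov{\Z}_\ell$ is a direct sum of $\zeta_N$-eigenspaces of rank $r$. On each of them, after inverting $\ell$, $\Psi$ is a sum of $r$ characters. Their values lie in fields of ramification index at most $r$.

\smallskip
\noindent{\bf Case 1: $\Psi(\mathcal P)$ does not preserve $T$.} Choose $\sigma\in\mathcal P$ such that $\Psi(\sigma^\ell)$ preserves $T$ and $\Psi(\sigma)$ does not. Then $\sigma t\neq t$, for otherwise $f_\sigma=1$.

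Every eigenvalue $\lambda$ of $\Psi(\sigma)^{-1}$ has $v(\lambda-1)\geqslant1/r$. Hence $v(\lambda^\ell-1)\geqslant 1+1/r$ and $\lambda=g(\lambda^\ell)$, where $g(x)=\sum_m\binom{1/\ell}{m}(x-1)^m$. The $m$-th coefficient of $g$ has valuation at least $-m\ell/(\ell-1)$. So the divided differences of $g$ of order $i$ at the points $\lambda^\ell$ have valuation at least $-2i$. By Newton interpolation, on each eigenspace $\ell^{2r}\Psi(\sigma)^{-1}$ is a polynomial in $\Psi(\sigma)^{-\ell}$ with integral coefficients. Thus $\ell^{2r}f_\sigma$ is a homomorphism, and {\bf 1} holds.

\smallskip
\noindent{\bf Case 2: $\Psi(\mathcal P)$ preserves $T$.} The lattice $T'=\sum_\sigma\Psi(\sigma)T$ defines an abelian variety isogenous to $\mathcal A_t$, on which the $f_\sigma$ form a descent datum to $K_1$. The descended variety has unramified prime-to-$\ell$ torsion, since the $f_\sigma$ reduce to the identity. So it extends to an abelian scheme $\mathcal B$, with Tate module $T'$.

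All our varieties and isogenies are defined over $\ov{\Q}$. Hence $\mathcal B$ and its quasi-endomorphisms come from a finite extension $E/\Q_\ell$ of ramification index $r!$. The characters of $\Psi$ are then crystalline, with Hodge--Tate weights in $\{0,1\}$. On inertia, a crystalline character of $\Gal(\ov{E}/E)$ corresponds by class field theory to a character $x\mapsto\prod_\tau\tau(x)^{m_\tau}$ of $\cO_E^\times$. Here $\tau$ runs over the embeddings of $E$, and the $m_\tau$ are the Hodge--Tate weights, up to a sign convention (\cite[Proposition B.4]{Con}; see also \cite[Appendix to Ch.~III]{Se}).

So the ratio of two characters $\psi,\psi'$ of $\Psi$ which differ on $\mathcal G$ has exponents $m_\tau\in\{0,\pm1\}$, not all zero. The different of $E$ has valuation less than $1$, so $v(\sum m_\tau\tau(x))<1$ for some $x\in\cO_E$. Evaluating at $\exp(\ell x)$, we find $\sigma\in\mathcal P$ with $v(\psi(\sigma)-\psi'(\sigma))<2$.

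On each $\zeta_N$-eigenspace, the projector onto the $\psi$-part is therefore a product of fewer than $r$ operators
\[ \frac{\Psi(\sigma)-\psi'(\sigma)}{\psi(\sigma)-\psi'(\sigma)}\qquad(\sigma\in\mathcal P)\ , \]
each with denominator dividing $\ell^2$. Hence $\ell^{2r}T'\subseteq T\subseteq T'$, and {\bf 2} holds.
\end{proof}

\begin{thm}\label{Centre}
One has $v(q_I)\geqslant\rho$ for all $I\in\cN$, and $v(t_\alpha)\geqslant\rho$ for all $\alpha\notin\cN$.
\end{thm}

\begin{proof}
There are at most $n-3$ clusters. So we can choose $\gamma=2^{-i}/\ell$, with $0\leqslant i<n$, such that no $v(q_I)$ lies in $(\gamma/2,\gamma)$. Put $\Lambda=\{I:v(q_I)\geqslant\gamma\}$. Then $v(q_I)\geqslant\rho$ on $\Lambda$, and $\sum_{I\notin\Lambda}v(q_I)\leqslant1$.

Let $u$ be a uniformizer of $K$ and put $s=\lceil\gamma/v(u)\rceil$. As $\gamma\leqslant 1/r!$, the ring $\cO_K/(u^s)$ is $\F[u]/(u^s)$, and $\cO_{K_1}$ maps to it through $\F$. Teichm\"uller expansions attach to the elements of $\cO_K$ series in $\F[[u]]$ with the same order and the same class modulo $u^s$. For any neighbour of $t$ to which Proposition \ref{Close} applies, we get
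\begin{equation}\label{hBound} v(u)\ord h_\alpha\geqslant\frac{\gamma}{2\ell^{2r+1}}\geqslant2\rho\qquad\text{for all }\alpha\notin\Lambda\ . \end{equation}

In case {\bf 1} of Lemma \ref{Dich}, the point $\sigma t$ is a neighbour of $t$, because $\sigma$ is wild. Apply \eqref{hBound} to the series attached to $t$ and to the $h_\alpha$. Proposition \ref{Inj} then gives $\sigma t=t$, which is absurd.

So case {\bf 2} holds. For $\lambda\in\F$ put $t'(u)=t(u+\lambda u^2)$, a neighbour of $t(u)$. Over $\F[u]/(u^s)$ the scheme $\mathcal B$ is constant, so the substitution does not change it. We obtain a homomorphism $\mathcal A_t\to\mathcal B\to\mathcal A_{t'}$ lifting $\ell^{2r}$, and \eqref{hBound} applies.

Fix $\alpha\notin\Lambda$. Let $f(u)$ be $q_\alpha$ if $\alpha$ is a cluster, and $t_\alpha$ otherwise. Suppose $f$ has finite order $m$. The coefficient of $u^{2m}$ in $f(u+\lambda u^2)-f(u)$ is a polynomial in $\lambda$ of degree exactly $m$. So $\ord h_\alpha\leqslant 2m$ for a suitable $\lambda$, and \eqref{hBound} gives $m\,v(u)\geqslant\rho$.
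\end{proof}

\section{Configurations with bad reduction}\label{SecBad}
Take $\Lambda=\cN$, $B=W$ and $t^0=0$ in Section \ref{SecTr}. Then $\Pi$ identifies $D_j\otimes K_0$ with $M\otimes K_0$, and by Theorem \ref{Centre} we can evaluate $\Pi$ at $t$. The components of the special fibre give a decomposition $D_j=\bigoplus_VD_{j,V}$, which $\varphi$ respects.

\begin{lem}\label{Lattices}
For every small lift, $D_{j,V}\subseteq M_V\subseteq\ell^{-k}D_{j,V}$.
\end{lem}

\begin{proof}
Let $X_V/W$ be the smooth, possibly disconnected, curve above the component $V$ at $t=0$. Away from the nodes and branch points its deformation over $\cO$ is trivial. So restriction to this open set is a horizontal map $H_j\to D_{j,V}\otimes K_0[[t]]$, which is the projection at $t=0$.

It sends $\omega_i$ to $\prod_{I\supseteq V}q_I^{-\vt_I}$ times a series in the $q_I$ and $t_\alpha$. The constant term is $0$ if $i\notin V$. If $i\in V$ it is, up to a unit independent of $i$, the form of Section \ref{SubEig} on $X_V$ attached to the child of $V$ containing $i$; the exponent of a child $J$ is $\vt_J$. Comparing with $\Pi$, we see that $M_V$ is the lattice spanned by these forms in $D_{j,V}\otimes K_0$.

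Integrating their polar parts only requires division by numbers $\vt_J+m$, where $J$ is $V$ or one of its children and $m=O(1)$ is an integer. These have valuation at most $k$. A form whose polar parts have integral primitives defines an integral de Rham class. So $\ell^kM_V\subseteq D_{j,V}$, and likewise $\ell^kM_V^*\subseteq D_{-j,V}$. Since $\ell^k\langle\ ,\ \rangle$ is perfect on $M_V\times M_V^*$, the second inclusion gives $D_{j,V}\subseteq M_V$.
\end{proof}

\begin{thm}\label{NoBad}
The set $\cN$ is empty, and $t$ is defined over $K_1$.
\end{thm}

\begin{proof}
Suppose that there is a cluster. Take a maximal one $I$, and put $m=v(q_I)>0$.

For an affine lift, $F_j(t)$ is spanned by $\Pi e$. The component of $e$ in $M_V$ has valuation exactly $v(Q_V)$, because the weighted means of the children of $V$ are at mutual distance $|Q_V|$. By \eqref{Block} the same is true of $Ge$. Hence, with valuations measured by the lattice $M$,
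\begin{equation}\label{Ratio} v\big((\Pi e)_I\big)-v\big((\Pi e)_{I_0}\big)=(1-\vt_I)\,m\ . \end{equation}
By Lemma \ref{Digits} we can prescribe $\vt_I\in[1/2,1]$ up to an error $n\ell^{-k}$: share this value equally among the indices in $I$, and share $3/4$ among those in $I_0\setminus I$.

\smallskip
\noindent{\bf Case 1: $m\leqslant\ell^{k/2}$.} Choose an affine lift with $0<1-\vt_I\leqslant3n\ell^{-k}$. Then \eqref{Ratio} lies strictly between $0$ and $1/r!$. This is impossible for a line defined over $K_1$.

\smallskip
\noindent{\bf Case 2: $m>\ell^{k/2}$.} Choose $j$ such that the elements $\ell^{4ki}j\mu$, for $0\leqslant i\leqslant r$, have affine lifts whose values $\vt_I$ differ pairwise by at least $1/(3n)$. For a line, let $\nu$ be the difference of valuations in \eqref{Ratio}, now measured by the crystalline lattices. By Lemma \ref{Lattices}, our $r+1$ Hodge lines have $\nu=(1-\vt_I)m+O(k)$.

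One application of $\varphi$ changes $\nu$ by at most $1$. Move all the lines to $D_{\ell^{4kr}j}$ by powers of $\varphi$. Their invariants then differ pairwise by at least $m/(3n)-O(k)>0$. So $L$ has $r+1$ eigenlines there, a contradiction.

\smallskip
Thus $\cN=\emptyset$. For $\sigma\in\mathcal G$, Theorem \ref{Centre} shows that $t$ and $\sigma t$ satisfy the hypotheses of Proposition \ref{Inj}. Hence $\sigma t=t$.
\end{proof}

\section{Configurations with good reduction}\label{SecGood}
Let $t^0$ be a $W$-valued point as close as possible to $t$, and put $\epsilon=\min_\alpha v(t_\alpha-t^0_\alpha)$. By Theorem \ref{NoBad}, $\epsilon\geqslant1/r!$, and $\epsilon$ is either infinite or not an integer. We identify $D_j$ with the fibre of $H_j$ at $t^0$. In this section $e$ denotes the configuration at $t^0$.

\subsection{The Frobenius matrix}
Let $d\in\{0,\dots,\ell-1\}^n$ have sum $2\ell-2$ and vanish outside $\{1,2,3,n\}$. Put
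\[ g_d=\prod_{i=1}^3(x-e_i)^{\ell-1-d_i}\in\F[x]\ . \]
This polynomial has degree $\ell-1+d_n\leqslant 2\ell-2$.

Suppose that the vectors $\theta$ and $\theta^+$ of fractional parts of $j\mu$ and $\ell j\mu$ both have sum $2$, and that $\theta^+=\ell\theta-d$. Choose bases of $D_j$ and $D_{\ell j}$ which start with the generators $\eta$ and $\eta^+$ of $F^1$ from Section \ref{SubEig}. As for any abelian scheme over $W$, the matrix of $\varphi$ has the form
\begin{equation}\label{Matrix}
\Phi\cdot\mathrm{diag}(\ell,1,\dots,1)\ ,\qquad \Phi=\begin{pmatrix}*&*\\ \beta&\Phi_0\end{pmatrix}\in GL_r(W)\ ,
\end{equation}
where $\Phi_0$ is a square matrix of size $r-1$.

\begin{lem}\label{DO}
There are two nonzero linear forms $\lambda_1,\lambda_2$ on the polynomials of degree at most $2\ell-2$ over $\F$, independent of $j$ and $d$, such that:
\begin{itemize}
\item[{\bf 1.}] if $\lambda_1(g_d)\neq0$, then $\Phi_0$ is invertible;
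\item[{\bf 2.}] if $\lambda_2(g_d)\neq0$, then $\beta\not\equiv0\pmod\ell$.
\end{itemize}
\end{lem}

\begin{proof}
Put $f_1=\prod_{i\leqslant3}(x-e_i)$ and $f_2=\prod_{3<i<n}(x-e_i)$. The dual of $D_{\ell j}/F^1$ consists of the holomorphic forms
\[ \eta_P=P(x)\prod_{i<n}(x-e_i)^{\theta_i^+-1}dx\ ,\qquad\deg P\leqslant n-4\ . \]
Modulo $\ell$, the form $\eta_P$ is an $\ell$-th power times $g_dP\,dx/f_2$, and $\Phi_0$ is dual to the Cartier operator. Suppose this operator kills $\eta_P\neq0$. Then $g_dP\,dx/f_2$ is exact, so it has no residues, and $P$ is a constant multiple of $f_2$. Thus $g_d\,dx$ is exact. This proves {\bf 1}, with $\lambda_1$ the coefficient of $x^{\ell-1}$.

For {\bf 2} we follow \cite{DO}. Choose local lifts modulo $\ell^2$ of the relative Frobenius $F$ of $\PP^1$, compatible with the logarithmic structure along $\Sigma=\{e_1,\dots,e_n\}$. Their differences define a class $o\in H^1(\PP^1,F^*T(-\log\Sigma))$. The cover is tame, so the lifts extend uniquely to $X_e$. By \cite[\S 2]{DI}, the image of $\varphi(\eta)/\ell$ in $H^1(\cO)$ is, up to sign, the contraction of $F^*\eta$ with the pull-back of $o$. Its pairing with $\eta_{f_2}$ is therefore a unit times the Serre pairing of $o$ with
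\[ F^*\eta\otimes\eta_{f_2}=g_d\cdot F^*(dx/f_1)\otimes dx\ . \]
Put $\Sigma_4=\{e_1,e_2,e_3,e_n\}$. As $g$ runs over the polynomials of degree at most $2\ell-2$, the tensors $g\cdot F^*(dx/f_1)\otimes dx$ run over all sections of $F^*\Omega(\log\Sigma_4)\otimes\Omega$. So this pairing defines a linear form $\lambda_2$, which is the obstruction to lifting $F$ to the pair $(\PP^1,\Sigma_4)$ modulo $\ell^2$.

A lift $\tilde F$ would give a nonzero map $d\tilde F/\ell:F^*\Omega(\log\Sigma_4)\to\Omega(\log\Sigma_4)$, from a line bundle of degree $2\ell$ to one of degree $2$. Hence $\lambda_2\neq0$.
\end{proof}

\begin{lem}\label{Greedy}
There is a vector $d$ as above with $\lambda_1(g_d)\lambda_2(g_d)\neq0$.
\end{lem}

\begin{proof}
Let $S_m$ be the space of binary forms of degree $m$, and let $l_1,l_2,l_3,l_n$ be linear forms vanishing at the points of $\Sigma_4$. The $g_d$ are the monomials of degree $2\ell-2$ in the $l_i$ with all exponents at most $\ell-1$. We build one of them a factor at a time.

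Suppose $g$ is a monomial of degree $2\ell-2-m$, with $m\geqslant1$ and exponents at most $\ell-1$, such that neither $\lambda_1$ nor $\lambda_2$ vanishes on $gS_m$. For $i\neq i'$ one has $l_iS_{m-1}+l_{i'}S_{m-1}=S_m$. So each linear form vanishes on $gl_iS_{m-1}$ for at most one $i$. Also, at most one $l_i$ already has exponent $\ell-1$ in $g$. Thus one of the four factors is still available, and we continue until $m=0$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
Fix $d$ as in Lemma \ref{Greedy}. By Lemma \ref{Digits}, some $j\mu$ has a vector of fractional parts $\theta^{(0)}$ with sum $2$ which is congruent to $d/(\ell-1)$ modulo $\ell^r$. Define
\[ \theta^{(i+1)}=(\theta^{(i)}+d)/\ell\qquad(0\leqslant i<r)\ . \]
These vectors are $\ell$-integral, lie in $(0,1)^n$ and have sum $2$. So $\theta^{(i)}$ is the vector of fractional parts of $\ell^{-i}j\mu$. Replace $j$ by $\ell^{-r}j$. Then both conclusions of Lemma \ref{DO} hold at each step of
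\[ D_j\longrightarrow D_{\ell j}\longrightarrow\cdots\longrightarrow D_{\ell^rj}\ . \]

In each of these spaces we describe the line spanned by $(1,w)$ by its coordinate $w\in K_1^{r-1}$. Apply \eqref{KS} with $\xi=\omega_1-\omega_n$, for the lift obtained by subtracting $1$ from $\theta_1$ and $\theta_n$. It shows that the Kodaira--Spencer map from the tangent space at $t^0$ to $\mathrm{Hom}(F^1,D/F^1)$ is an isomorphism over $W$. Since $\epsilon>1/(\ell-1)$, Taylor's formula shows that each of the Hodge lines at $t$ has $v(w)=\epsilon$.

Now consider $\varphi^{-1}$ on the disc $v(w)>0$, using \eqref{Matrix}. The matrix $\Phi^{-1}$ maps this disc isometrically onto the residue disc of $-\Phi_0^{-1}\beta$, a vector of valuation $0$. The inverse of the diagonal factor then multiplies $w$ by $\ell$. So $\varphi^{-1}$ maps the disc into the set $v(w)=1$, and it multiplies all distances by $|\ell|$.

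Let $w_i$ be the coordinate of the line $\varphi^{-i}F_{\ell^ij}(t)\subset D_j\otimes K_1$, for $0\leqslant i\leqslant r$. As $\epsilon\neq1$, we obtain
\[ v(w_{i+1}-w_i)=i+\min(1,\epsilon)\qquad(0\leqslant i<r)\ . \]
These valuations are finite and strictly increasing, so $w_0,\dots,w_r$ are distinct. They give $r+1$ eigenlines of $L$ in $D_j\otimes K_1$, which contradicts Section \ref{SubLines}. Hence no $A_e$ has CM.

The last assertion of the theorem follows, because isogeny factors of CM abelian varieties have CM. \qed

\subsection{Proof of Corollary \ref{CorMain}}
Put $H=(\log N)^C$. There are $O(H^n)$ nontrivial relations with coefficients at most $H$, and each is satisfied by $O(HN^{n-2})$ elements $\mu$ killed by $N$. The number of $\mu$ of exact order $N$ is $\gg N^{n-1}$. So it suffices to treat $H$-generic $\mu$.

At a point of $\ov{M}_{0,n}$, the limit of $A_e$ is isogenous to a product of powers of the primitive Jacobians attached to the components. The exponents on a component are the sums of the $\mu_i$ over the parts of a partition. They are again $H$-generic, and their order divides $N$. By Theorem \ref{Main}, a component with at least four special points contributes a factor without CM. A component with three special points gives a quotient of a Fermat curve, whose Jacobian has CM. \qed

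\begin{rem}
Some hypothesis on $\mu$ is necessary: the curve $y^N=x^{n-1}-1$ has a CM Jacobian for every $N$, and its exponents satisfy $\mu_1=\mu_2$. We do not classify the CM fibres when $\mu$ satisfies a small relation. Nor do we prove that $(\log N)^C$ can be replaced by a constant depending only on $n$. The logarithm enters through the size of $\ell$ and through the small divisors $m-\lambda$ in Lemma \ref{Gauge}.
\end{rem}

\end{document}
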